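\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{lemma}{Lemma}
\newcommand{\Pol}{\mathrm{Pol}}

\begin{document}

\title[Finitely generated clones of bounded posets]{The clone of a bounded poset is finitely generated iff it contains a near-unanimity function}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The clone of monotone functions of a finite poset with a greatest or a least element is shown to be finitely generated if and only if it contains a near-unanimity function. This completes the description of the finitely generated maximal clones on finite sets.
\end{abstract}
\maketitle

\section{Preamble}

A finite poset $P$ is called \emph{bounded} if it has a least and a greatest element. The monotone functions on such a poset form a maximal clone $\Pol(P)$, and these clones make up one of the six families in Rosenberg's list of maximal clones \cite{Ros}. In 1978 Lau proved that all clones in the other five families are finitely generated, and that so is $\Pol(P)$ when $|P|\le 7$ \cite{Lau}. This left \textbf{FG-Problem}: describe the finite bounded posets whose clones are finitely generated.

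A sufficient condition is that $\Pol(P)$ contains a near-unanimity function \cite{BP}. In 1986 Tardos found the first bounded poset whose clone is not finitely generated; it has eight elements \cite{Tar}. Z\'adori solved the problem for series-parallel posets, where the sufficient condition is also necessary \cite{Zad}. Dudakova obtained a criterion for posets of width two, see \cite{Dud}. Kunos, Mar\'oti and Z\'adori adapted Tardos's proof to another family and pointed out posets that are beyond its scope \cite{KMZ}. More on the history can be found in \cite{Sze}.

Here we solve \textbf{FG-Problem}: the sufficient condition is necessary for every bounded poset. One of the two bounds is enough for this. Both cannot be dropped, because crowns have finitely generated clones and no near-unanimity function \cite{DR}.

Our starting point is Zhuk's proof that the existence of a near-unanimity function is decidable \cite{Zhuk}. He treats a formula as a graph, unfolds its cycles to get a tree, and lengthens a chain by repeating a piece, which is possible because there are only finitely many binary relations on a finite set. All the while the formula keeps an essential tuple, that is, a tuple that fails but can be repaired in any one place. We use unfolding and lengthening for another purpose: to move the place where a formula fails in a way that a function of small arity cannot detect.

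Several other ideas are borrowed. The predicate consisting of the tuples that satisfy all but a few formulas of a family goes back to Tardos \cite{Tar}. Moving a single defect around a graph is familiar from lower bounds for pebble games \cite{CFI}. Section 5 uses the iteration technique of tame congruence theory, and its alternative is modelled on the conditions for congruence join-semidistributivity \cite{HM}.

\section{Structure of the paper}

Section 3 contains the basic definitions, the main theorem and its corollaries.

In Section 4 we attach to a poset without a near-unanimity function a clone $C$ in which the two binary projections cannot be deformed into each other. We state that $C$ has a barrier or a gate, and that each of these prevents finite generation. The main theorem is then derived from these three statements.

Section 5 shows that a barrier or a gate exists. This part is purely algebraic.

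In Section 6 we introduce formulas laid out along a graph. Its main lemma glues functions assigned to the vertices of the graph into one monotone function.

Section 7 explains how a transformation of formulas shows that the glued function is not a superposition of monotone functions of a given arity.

The last section constructs the formulas and their transformations. A barrier leads to tree-formulas, and a gate leads to chain-formulas.

\section{Main results}

Let $P$ be a finite poset. Tuples, and maps into $P$, are compared coordinatewise. By $\Pol(P)$ we denote the set of all monotone functions $P^n\to P$, $n\ge1$. It is a \emph{clone}: it contains the projections and is closed under superposition. A clone is \emph{finitely generated} if it is the least clone containing some finite set of functions. A function $f$ of arity at least $3$ is a \emph{near-unanimity function} if $f(a_1,\dots,a_n)=a$ whenever at most one $a_i$ differs from $a$.

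\begin{theorem}\label{main}
Suppose $P$ is a finite poset with a greatest or a least element. Then $\Pol(P)$ is finitely generated if and only if it contains a near-unanimity function.
\end{theorem}

Together with the results of Rosenberg and Lau quoted above, this gives

\begin{corollary}
A maximal clone on a finite set fails to be finitely generated exactly when it is the clone of a bounded order with no monotone near-unanimity function.
\end{corollary}

The existence of a monotone near-unanimity function on a finite connected poset can be tested in polynomial time \cite{KS}. So we also get

\begin{corollary}
Given a finite poset $P$ with a greatest or a least element, one can decide in polynomial time whether $\Pol(P)$ is finitely generated.
\end{corollary}

\section{Main statements}

The proof of Theorem \ref{main} uses only the following known facts. A function is \emph{idempotent} if $f(a,\dots,a)=a$ for all $a$. A subset of a poset is \emph{connected} if its comparability graph is connected.

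\begin{theorem}\label{known}
\textup{(a)} \cite{BP} A clone on a finite set that contains a near-unanimity function is finitely generated.

\textup{(b)} \cite{KS,LZ} Suppose that every nonempty subset of a finite poset $P$ closed under all idempotent monotone functions is connected. Then $\Pol(P)$ contains a near-unanimity function.
\end{theorem}

In (b), Kun and Szab\'o \cite{KS} derive congruence modularity from the hypothesis, and Larose and Z\'adori \cite{LZ} derive a near-unanimity function from modularity.

\emph{From now on $P$ has a greatest element $\top$ and no monotone near-unanimity function.} The binary projections are denoted by $\pi_0,\pi_1$, or by $x,y$ inside terms. For $E\subseteq P$ let $C_E$ be the clone of all monotone $f$ such that $f(a,\dots,a)=a$ for every $a\in E$. A \emph{fence} of length $\ell$ in a clone is a sequence $f_0,\dots,f_\ell$ of its functions, all of one arity, in which consecutive terms are comparable or equal.

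\begin{lemma}\label{choice}
There are $D\subseteq P$ and $p\in P\setminus D$ such that $D$ and $D\cup\{p\}$ are down-sets, and $\pi_0,\pi_1$ are joined by a fence in $C_D$ but not in $C_{D\cup\{p\}}$.
\end{lemma}

\begin{proof}
In $C_\varnothing$ both projections are below the constant $\top$. In $C_P$ no fence joins them. Indeed, evaluating such a fence at $(a,b)$ would connect $a$ to $b$ inside any subset that contains $a,b$ and is closed under $C_P$, and Theorem \ref{known}(b) would apply. It remains to add the elements of $P$ one at a time along a linear extension.
\end{proof}

Fix such $D$ and $p$, and put $C=C_{D\cup\{p\}}$. Functions joined by a fence in $C$ are called \emph{homotopic}, written $f\simeq g$. By monotonicity, $\simeq$ is compatible with superposition. Also
\[
f(x,\dots,x)\simeq x\qquad\text{for every }f\in C,
\]
since both sides are below the function that fixes $D\cup\{p\}$ pointwise and sends all other elements to $\top$. Let $M$ be the finite set of homotopy classes of binary functions of $C$. We denote a class by any of its members. Thus $x\ne y$ in $M$.

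A \emph{barrier} is a set $B\subseteq M$ such that $x\in B$, $y\notin B$, and for every ternary $w\in C$
\begin{equation}\label{bar}
w(x,y,x)\in B,\ \ w(x,x,y)\in B\ \Longrightarrow\ w(x,y,y)\in B.
\end{equation}
A \emph{gate} is a ternary $q\in C$ together with binary $u_0,u_1\in C$ such that $u_0\not\simeq u_1$ and
\begin{equation}\label{gate}
\begin{gathered}
q(z,x,x)\simeq x,\qquad q(q(z,x,y),x,y)\simeq q(z,x,y),\\
q(u_j(x,y),x,y)\simeq u_j(x,y)\quad (j=0,1).
\end{gathered}
\end{equation}

The first of the next three theorems is proved in Section 5, the other two in Section 8.

\begin{theorem}\label{alt}
There exists a barrier or a gate.
\end{theorem}

\begin{theorem}\label{tree}
Suppose there is a barrier. Then $\Pol(P)$ is not finitely generated.
\end{theorem}

\begin{theorem}\label{chain}
Suppose there is a gate. Then $\Pol(P)$ is not finitely generated.
\end{theorem}

\begin{proof}[Proof of Theorem \ref{main}]
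One direction is Theorem \ref{known}(a). Reversing the order does not change the clone, so for the other direction we may assume that there is a greatest element. If there is no monotone near-unanimity function, then by Theorem \ref{alt} one of Theorems \ref{tree} and \ref{chain} applies.
\end{proof}

\section{Barriers and gates}

The functions of $C$ act on $M$ by superposition. This makes $M$ an idempotent algebra on which homotopic functions act equally. Also, $M$ is a monoid under $gh=g(x,h(x,y))$, with identity $y$ and zero $x$. Recall that every element of a finite monoid has a power $g$ with $gg=g$; in this section such elements are called \emph{idempotents}.

Let $T$ be the monoid of homotopy classes of ternary functions of $C$, with product $ff'=f(f'(z,x,y),x,y)$. The map
\[
\delta:T\to M,\qquad \delta(f)=f(y,x,x),
\]
is a homomorphism of monoids.

\begin{proof}[Proof of Theorem \ref{alt}]
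Choose an idempotent $g\ne x$ of $M$ with $|Mg|$ as small as possible; $y$ is one candidate. The set $Mg$ is the subalgebra of $M$ generated by $x$ and $g$. Let $A$ be its quotient by a maximal proper congruence, and let $a,b$ be the images of $x,g$. Then $A$ is simple and is generated by $a,b$. We have $a\ne b$ because $A$ is an idempotent algebra with more than one element, and $g(a,b)=b$ because $gg=g$. Put
\[
B=\{k\in M\mid b\text{ is not in the subalgebra of $A$ generated by $a$ and }k(a,b)\}.
\]
Then $x\in B$ and $y\notin B$. Assume that $B$ is not a barrier, and let $w$ violate \eqref{bar}. We construct a gate.

Put $h=w(x,g,x)\in Mg$. If $g=kh$ for some $k\in M$, then $b=k(a,w(a,b,a))$, contrary to $w(x,y,x)\in B$. Hence $Mh\subsetneq Mg$. By the choice of $g$, the only idempotent in $Mh$ is $x$, so every element of $Mh$ has a power equal to $x$. Since $(khk')^{n+1}=kh(k'kh)^nk'$, we conclude that
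\begin{equation}\label{nil}
\text{the only idempotent in }MhM\text{ is }x.
\end{equation}

Let $f\in T$ act on $A$ by $c\mapsto f(c,a,b)$. These maps are all the unary polynomials of $A$, since $a,b$ generate $A$. Put
\[
e=w(x,g(x,z),y)\in T,\qquad J=TeT.
\]
Then $\delta(e)=h$, so $\delta(J)\subseteq MhM$. The element $e$ maps $a$ to $w(a,a,b)$ and $b$ to $w(a,b,b)$. These images differ, because $w(x,x,y)\in B$ and $w(x,y,y)\notin B$.

Call two elements of $A$ equivalent if their images agree under every $f\in J$. Since $JT\subseteq J$, this equivalence is preserved by unary polynomials, so it is a congruence. It does not relate $a$ and $b$, so it is the equality. Thus every pair of distinct elements is mapped to a pair of distinct elements by some member of $J$. Apply this repeatedly until an ordered pair recurs. We get $f\in J$ with two distinct fixed points $k_0(a,b)$ and $k_1(a,b)$, where $k_0,k_1\in M$.

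Let $q$ be a power of $f$ that is an idempotent of $T$. By \eqref{nil}, $\delta(q)=x$. This gives the first two conditions in \eqref{gate}. The functions $u_j=q(k_j,x,y)$ satisfy the third. They are not homotopic, since $u_j(a,b)=k_j(a,b)$.
\end{proof}

\section{Formulas over a graph}

For a tuple $k\in P^n$ put $\nu(k)=p$ if all entries of $k$ are at most $p$, and $\nu(k)=\top$ otherwise. The map $\nu$ is monotone, and $f\le\nu$ for every $f\in C$. We call a map $\varphi:D^n\to P$ \emph{regular} if it is monotone, $\varphi\le\nu$, and $\varphi(a,\dots,a)=a$ for all $a\in D$. By $\widehat\varphi$ we denote its extension to $P^n$ that equals $\nu$ outside $D^n$.

\begin{lemma}\label{hat}
Suppose $\varphi$ is regular. Then $\widehat\varphi\in C$. If the restriction of $f\in C$ to $D^n$ is comparable with $\varphi$, then $f\simeq\widehat\varphi$.
\end{lemma}

\begin{proof}
The map $\widehat\varphi$ is monotone because $D^n$ is a down-set and $\varphi\le\nu$. It sends $(p,\dots,p)$ to $p$, so it lies in $C$. The restriction $\psi$ of $f$ is regular, $f\le\widehat\psi$, and $\widehat\psi$ is comparable with $\widehat\varphi$.
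\end{proof}

Below we use the same symbol for a function and for its restriction to $D^n$.

A \emph{scheme} is a finite simple graph $\Gamma$ without triangles or isolated vertices, together with a finite set of \emph{ports}. Each port $\sigma$ has an arity, which is $2$ unless stated otherwise, and a nonempty set of vertices $N(\sigma)$, its \emph{support}. Edges are regarded as two-element sets. The scheme has the following \emph{rows} $z$, each with a support $N(z)$:
\begin{itemize}
\item a \emph{lower} row $(v,a)$ with support $\{v\}$, for every vertex $v$ and $a\in D$;
\item an \emph{upper} row $(\varepsilon,a)$ with support $\varepsilon$, for every edge $\varepsilon$ and $a\in D$;
\item an \emph{upper} row $(\sigma,k)$ with support $N(\sigma)$, for every port $\sigma$ of arity $n$ and $k\in D^n$.
\end{itemize}
A \emph{column} is a map $s$ from the rows to $P$. We write $s[\sigma]$ for the map $k\mapsto s(\sigma,k)$. A column is \emph{standard} if it has value $a$ in all rows $(v,a)$ and $(\varepsilon,a)$. So a standard column is specified by the maps $s[\sigma]$.

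The rows are the unbound variables of our formulas. The bound variables are grouped into layers. Let $X$ be an edge or a one-vertex set. A \emph{layer} of arity $n$ at $X$ is a family of variables $\varphi(k)$, $k\in D^n$, with the inequalities
\[
\varphi(k)\le\varphi(k')\quad(k\le k'),\qquad
(v,a)\le\varphi(a,\dots,a)\le(\varepsilon,a)\quad(v\in X\subseteq\varepsilon,\ a\in D).
\]
The layer may \emph{use} a port $\sigma$ of arity $n$ with $X\subseteq N(\sigma)$; this adds the inequalities $\varphi(k)\le(\sigma,k)$. A \emph{$\Gamma$-formula} is a conjunction of finitely many layers and of some inequalities $\varphi(k)\le\psi(k')$, where $\varphi$ is a layer at $X$ and $\psi$ is a layer at $X'\supseteq X$. All variables of the layers are existentially quantified over $P$. Every monotone function, applied row by row, preserves the set of columns satisfying a $\Gamma$-formula.

Let $v_0,\dots,v_\ell$ be a walk with $\ell\ge1$, and let $\sigma_i$ be a port whose support contains $v_{i-1}$ and $v_i$. The corresponding \emph{chain} has binary layers $\varphi_i$ at $\{v_i\}$, binary layers $\psi_i$ at $\{v_{i-1},v_i\}$ using $\sigma_i$, and the pointwise inequalities $\varphi_{i-1}\le\psi_i\ge\varphi_i$. Repeated visits to a vertex or an edge get different layers.

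\begin{lemma}\label{ch}
Suppose $s$ is a standard column.

\textup{(a)} If $f_0,\dots,f_\ell$ is a fence of binary functions in $C_D$ and $f_{i-1},f_i\le s[\sigma_i]$ for all $i$, then $s$ satisfies the chain with $\varphi_i=f_i$.

\textup{(b)} If $s[\sigma_i]\le\nu$ for all $i$, then in any satisfying assignment all layers of the chain are regular, and their extensions are homotopic.
\end{lemma}

\begin{proof}
In (a) take $\psi_i=\max(f_{i-1},f_i)$. In (b) regularity is immediate, and Lemma~\ref{hat} applies to neighbouring layers.
\end{proof}

In case (b) the common element of $M$ is called the \emph{class} of the chain under the assignment. By Lemma \ref{hat}, if $s[\sigma_i]=u$ for some $i$ and some $u\in C$, then the class is $u$.

\begin{lemma}\label{glue}
Suppose $c_1,\dots,c_m,t$ are standard columns, and an $m$-ary function $g_v\in C_D$ is assigned to every vertex $v$, so that
\begin{enumerate}
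\item for every port $\sigma$, either $t[\sigma]=\nu$ or $N(\sigma)$ is an edge;
\item the functions at adjacent vertices are comparable;
\item $g_v(c_1[\sigma],\dots,c_m[\sigma])\le t[\sigma]$ whenever $v$ is at distance at most $1$ from $N(\sigma)$.
\end{enumerate}
Then some monotone function, applied to $c_1,\dots,c_m$ and to columns that satisfy all $\Gamma$-formulas, gives a column $t'$ such that every $\Gamma$-formula satisfied by $t'$ is satisfied by $t$.
\end{lemma}

\begin{proof}
Let $\mu$ be a monotone map from the nonempty sets of vertices, ordered by inclusion, to $P$. We call the column $z\mapsto\mu(N(z))$ a \emph{marker}. It satisfies every $\Gamma$-formula: give all variables of a layer at $X$ the value $\mu(X)$.

Form the matrix whose columns are $c_1,\dots,c_m$ and all markers. Let $m'$ be the number of its columns and let $\rho(z)\in P^{m'}$ be the tuple in row $z$. We apply $g_v$ to tuples from $P^{m'}$ by using their first $m$ entries. Let $N^+(z)$ be the set of vertices at distance at most $1$ from $N(z)$. By (3), and since $g_v\in C_D$,
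\begin{equation}\label{upper}
g_v(\rho(z))\le t(z)\quad\text{for every upper row $z$ and every }v\in N^+(z).
\end{equation}
Call an upper row \emph{narrow} if its support is an edge. Let $\Omega$ be the down-set of $P^{m'}$ generated by the tuples of the narrow rows. It contains the tuples of the lower rows, because $\rho(v,a)\le\rho(\varepsilon,a)$ for $v\in\varepsilon$. We assign to each $\xi\in\Omega$ a subset $X(\xi)$ of an edge so that
\begin{itemize}
\item[(i)] $\xi\le\xi'$ implies $X(\xi)\subseteq X(\xi')$;
\item[(ii)] $\xi\le\rho(z)$ implies $X(\xi)\subseteq N^+(z)$;
\item[(iii)] if $X(\xi)=\varnothing$, then $P$ has a least element and $\xi$ is not the tuple of a lower row.
\end{itemize}

Suppose first that $P$ has a least element $\bot$. Note that $\bot\ne\top$. For a vertex $v$ let $\mu_v(Y)=\top$ if $v\in Y$, and $\mu_v(Y)=\bot$ otherwise. Let $X(\xi)$ consist of those $v$ for which the entry of $\xi$ at the marker $\mu_v$ is not $\bot$. Then $\xi\le\rho(z)$ implies $X(\xi)\subseteq N(z)$, and $X(\rho(v,a))=\{v\}$. All requirements follow.

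Otherwise $P$ has two distinct minimal elements $a_1,a_2$. Given disjoint supports $N_1,N_2$, put $\mu(Y)=a_i$ if $Y\subseteq N_i$, and $\mu(Y)=\top$ for all other $Y$. This marker shows that the tuples of two rows with disjoint supports have no common lower bound. Let $X(\xi)$ be the intersection of the supports of all narrow rows $z$ with $\xi\le\rho(z)$. These are pairwise intersecting edges and $\Gamma$ has no triangles, so $X(\xi)\ne\varnothing$. Property (i) is clear. If $\xi\le\rho(z)$ for any row $z$, then $X(\xi)$ lies in an edge that meets $N(z)$, which gives (ii).

In both cases define
\[
f(\xi)=\begin{cases}
\max\{g_v(\xi)\mid v\in X(\xi)\},&\xi\in\Omega,\\
p,&\xi\notin\Omega,\ \xi\le\rho(z)\text{ for an upper row $z$ with }t(z)=p,\\
\top,&\text{otherwise.}
\end{cases}
\]
The maximum exists by (2) and (iii), where $\max\varnothing=\bot$. We claim that
\begin{equation}\label{below}
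f(\xi)\le t(z)\quad\text{whenever $z$ is an upper row and }\xi\le\rho(z).
\end{equation}
For $\xi\in\Omega$ this follows from (ii) and \eqref{upper}. If $\xi\notin\Omega$, then $z$ is not narrow, so $t(z)\in\{p,\top\}$ by (1), and the claim follows from the definition.

The function $f$ is monotone. Indeed, let $\xi\le\xi'$. If $\xi'\in\Omega$, use (i). Otherwise either $f(\xi')=\top$, or $f(\xi')=p$ and \eqref{below} gives $f(\xi)\le p$.

Put $t'(z)=f(\rho(z))$. Then $t'\le t$ on the upper rows by \eqref{below}. On the lower rows $t'=t$, by (iii) and because $g_v\in C_D$. Upper rows occur in $\Gamma$-formulas only as upper bounds, so every assignment that works for $t'$ works for $t$.
\end{proof}

To obtain condition (3) we will use \emph{padded} fences, in which the first two terms are equal and the last two terms are equal. By repeating terms, any finitely many fences can be made padded and of the same length.

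\section{Transformations of formulas}

In the next lemma, $F(i,h)$ should be thought of as a set of formulas that have a defect at the place $i$, with room to move it $h$ times. Condition (3) says that a fixed column does not notice the move.

\begin{lemma}\label{move}
Suppose the hypotheses of Lemma \ref{glue} hold, $r,K\ge1$, and $I$ is a finite set with $|I|>K$. For each $i\in I$ let $F(i,0)\supseteq F(i,1)\supseteq\dots$ be nonempty sets of $\Gamma$-formulas. Suppose that
\begin{enumerate}
\item $t$ satisfies none of these formulas;
\item each of $c_1,\dots,c_m$ satisfies all formulas of $F(i,0)$ for all but at most one $i$;
\item for every column $s$, all but at most $K$ indices $i$ have the following property: for every $h\ge0$ and $\Phi\in F(i,h+1)$ there are more than $rK$ indices $j$ such that some $\Phi'\in F(j,h)$ has the same truth value on $s$ as $\Phi$.
\end{enumerate}
Then $\Pol(P)$ is not generated by its functions of arity at most $r$.
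\end{lemma}

\begin{proof}
Call a column \emph{$h$-good} if it satisfies all formulas of $F(i,h)$ for all but at most $K$ indices $i$, and \emph{good} if it is $h$-good for some $h$.

Let $s=f(s_1,\dots,s_r)$, where $f$ is monotone and $s_1,\dots,s_r$ are good. They are $h$-good for a common $h$. Take an index $i$ with the property in (3) for $s$, and take $\Phi\in F(i,h+1)$. The columns $s_1,\dots,s_r$ have at most $rK$ exceptional indices altogether. So one of the formulas $\Phi'$ given by (3) is satisfied by all of them. Then $s$ satisfies $\Phi'$, and therefore $\Phi$. Hence $s$ is $(h+1)$-good.

Thus all monotone functions of arity at most $r$ preserve the set of good columns. If they generated $\Pol(P)$, every monotone function would preserve it. By (2), the column $t'$ from Lemma \ref{glue} would be good. Since $|I|>K$, it would satisfy a formula from some $F(i,h)$, and so would $t$. This contradicts (1).
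\end{proof}

\section{Proof of the main theorems}

In both proofs we fix an arbitrary $r\ge1$ and verify the hypotheses of Lemma \ref{move}. Let $f_0,\dots,f_\ell$ be a padded fence from $\pi_0$ to $\pi_1$ in $C_D$, given by Lemma \ref{choice}.

In the first proof the formulas are obtained by unfolding a digraph into a tree, and the defect moves away from the root.

\begin{proof}[Proof of Theorem \ref{tree}]
Let $B$ be a barrier. Put
\[
L=|P|^{|D|^2},\qquad K=4L,\qquad n=2rK,\qquad d=n(n-1).
\]
Let $w$ be a map of arity $d+1$, with arguments numbered $0,\dots,d$. Put $w^0=w(x,y,\dots,y)$. For $1\le j\le d$ let $w^j$ be obtained by substituting $y$ for argument $j$ and $x$ for all others. For $w\in C$ we have
\begin{equation}\label{wide}
w^1,\dots,w^d\in B\ \Longrightarrow\ w^0\in B.
\end{equation}
Indeed, by induction on $j$, substituting $y$ for arguments $1,\dots,j$ and $x$ for the others gives an element of $B$. The inductive step is \eqref{bar} for the ternary function $w(x,y,\dots,y,z,x,\dots,x)$ with $z$ in position $j+1$.

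\emph{The scheme.} Take the digraph on $I=\mathbb Z_2\times\mathbb Z_n$ with all arcs $(i,a)\to(i+1,b)$. The \emph{type} of this arc is $(i,b-a)$. There are $2n$ types, with $n$ arcs each, and every vertex is an end of exactly one arc of each type. Let $\Gamma$ be obtained by replacing every arc by a path of length $3\ell$. The path consists of two \emph{outer thirds} and a \emph{middle third}, each of length $\ell$. The ports are:
\begin{itemize}
\item $\alpha_v$ for $v\in I$, supported on the union of the outer thirds containing $v$;
\item $\alpha'_v$ for $v\in I$, of arity $d+1$, supported on $\{v\}$;
\item $\sigma_e$ for every arc $e$, supported on the union of the middle thirds of all arcs of the same type as $e$;
\item $\beta_{\varepsilon,0}$ and $\beta_{\varepsilon,1}$ for every edge $\varepsilon$ of a middle third, supported on $\varepsilon$.
\end{itemize}
Define standard columns $t$ and $c_v$, $v\in I$, by the table
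\[
\begin{array}{c|c|c|c}
 &\alpha_u,\ \alpha'_u&\sigma_e&\beta_{\varepsilon,j}\\ \hline
t&\nu&\nu&\pi_j\\
c_v&\nu\text{ if }u=v,\text{ else }\top&\pi_1\text{ if $v$ is an end of }e,\text{ else }\pi_0&\pi_j
\end{array}
\]
Let $x_v$ be the variable corresponding to $c_v$. Assign the projection $x_v$ to all vertices of the outer thirds containing $v$. Along the middle third of an arc $e=(u,v)$ assign the functions $f_i(x_u,x_v)$, $0\le i\le\ell$.

Conditions (1) and (2) of Lemma \ref{glue} are clear. Condition (3) holds for $\alpha_v$ and $\alpha'_v$, since by padding every vertex concerned carries $x_v$. Now let $e=(u,v)$, and let $e'$ have the type of $e$. Both $c_u[\sigma_{e'}]$ and $c_v[\sigma_{e'}]$ equal $\pi_1$ if $e'=e$, and both equal $\pi_0$ otherwise. These columns also agree on the ports $\beta_{\varepsilon,j}$. The common entries lie in $D$, so every $f_i$ returns them unchanged, and they are at most the entries of $t$. This proves (3) for the remaining ports.

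\emph{The formulas.} A \emph{link} along an arc $e=(u,v)$ is a chain on the path of $e$ that uses $\alpha_u$ on the first third and $\alpha_v$ on the last third. Its \emph{label} specifies the ports on the middle third. The label is either an arc $e'$ of the type of $e$, and then every edge there uses $\sigma_{e'}$, or a number $j\in\{0,1\}$, and then every edge $\varepsilon$ there uses $\beta_{\varepsilon,j}$.

A \emph{node} at $v\in I$ is a layer $w$ of arity $d+1$ at $\{v\}$ using $\alpha'_v$. It has one incoming link, along an arc entering $v$, and $d$ outgoing links, numbered $1,\dots,d$. The outgoing links correspond to the pairs $(e,e')$, where $e$ leaves $v$ and $e'\ne e$ has the type of $e$. The link $(e,e')$ runs along $e$. We require $w^0$ to be below the last layer of the incoming link, and $w^j$ to be below the first layer of the $j$-th outgoing link.

Start with a root node and attach a new node to the end of every outgoing link, up to some finite depth. The incoming link of the root and the outgoing links of the last level have no node at their other ends. Choose one node and call it the \emph{defect}. Label the links as follows:
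\begin{itemize}
\item the incoming link of the root has label $1$;
\item the outgoing links of the last level have label $0$;
\item any other link $(e,e')$ has label $e$ if it lies on the way from the root to the defect, and label $e'$ if it does not.
\end{itemize}
Let $F(v,h)$ consist of all these tree-formulas in which the defect is a node at $v$ with at least $h$ levels of nodes below it. We check the conditions of Lemma \ref{move}.

\emph{Condition (1).} Suppose $t$ satisfies a tree-formula. By Lemma \ref{ch}(b) every link has a class. Every node $w$ is regular, and by Lemma \ref{hat} the classes of its links are $(\widehat w)^0,\dots,(\widehat w)^d$. The links with label $0$ have class $x\in B$. Applying \eqref{wide} level by level, we find that all classes lie in $B$. But the link with label $1$ has class $y\notin B$.

\emph{Condition (2).} We show that $c_v$ satisfies every tree-formula whose defect is not at $v$. On the ports in the middle third of a link, $c_v$ equals $\pi_0$ or $\pi_1$. Call this projection the value of the link. Assign it to the layers of the middle third, and of the outer third containing $v$, if there is one. An outer third containing $u\in I\setminus\{v\}$ uses a port on which $c_v$ equals $\top$. By Lemma \ref{ch}(a) we can fill it in so that the layer at $u$ is $\pi_0$. To every node at such a vertex $u$ assign the projection onto argument $0$.

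Consider a node at $v$. Its links run along arcs with the end $v$, and no other arcs of their types have this end. So if the node is not on the way from the root to the defect, all its links have value $\pi_0$, and we take the projection onto argument $0$. If it is on this way, it is not the defect. Then its incoming link and exactly one outgoing link, say the $j$-th, have value $\pi_1$, and we take the projection onto argument $j$. All inequalities hold.

\emph{Condition (3).} Let $s$ be any column. Call an arc $e$ \emph{exposed} if $s[\sigma_e]\ne s[\sigma_{e'}]$ for all other arcs $e'$ of its type. There are $L$ maps $D^2\to P$, so at most $2nL$ arcs are exposed. Hence at most $4L=K$ vertices have $n/2$ or more exposed outgoing arcs.

Let $v$ be any other vertex and let $\Phi\in F(v,h+1)$. More than $n/2=rK$ arcs $e=(v,v')$ are not exposed, and their heads $v'$ are distinct. For such an arc choose $e'\ne e$ of the same type with $s[\sigma_{e'}]=s[\sigma_e]$. In the outgoing link $(e,e')$ of the defect, change the label from $e'$ to $e$. The truth value on $s$ does not change. The new formula has its defect at the end of this link, so it belongs to $F(v',h)$.
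\end{proof}

In the second proof a chain records how tokens are moved between boxes, and the defect is a box that creates tokens. We move it by repeating a piece of the chain, as in the last step of \cite{Zhuk}.

\begin{proof}[Proof of Theorem \ref{chain}]
Let $q,u_0,u_1$ be a gate. Let $Q$ be the set of all maps $D^2\to P$. Choose $\omega\ge1$ such that $R^{2\omega}=R^\omega$ for every binary relation $R$ on $Q$, where powers are taken under composition. Put
\[
K=6\omega\cdot2^{|Q|^2},\qquad n=(r+1)K+1,\qquad I=\{1,\dots,n\}.
\]
The \emph{boxes} are the elements of $I$ and $\omega$ extra boxes $e_1,\dots,e_\omega$, in a fixed order. A \emph{state} is a set of boxes, which we identify with a tuple of bits. Put $S_1=I$ and $S_0=I\setminus\{1,\dots,\omega\}$.

\emph{Functions that count tokens.} We use variables $x,y$ and two variables $x_i,x'_i$ for each box $i$. To \emph{set bit $i$ to $0$} in a function means to substitute $(x,y)$ for $(x_i,x'_i)$. To \emph{set it to $1$} means to substitute $(y,x)$. The result is denoted by $|_{i=b}$. Put
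\[
m_i(z_0,z_1)=q\bigl(z_0,\ q(z_1,x,x_i),\ q(z_1,x'_i,y)\bigr).
\]
The first condition in \eqref{gate} gives
\[
m_i(z_0,z_1)|_{i=b}\simeq q(z_b,x,y)\qquad(b=0,1).
\]
For a Boolean function $\gamma$ of the bits of some set of boxes, define $T_\gamma\in C$ by recursion. If the set is empty, $\gamma$ is $0$ or $1$, and $T_\gamma=u_\gamma(x,y)$. Otherwise let $i$ be its first box and put
\[
T_\gamma=q\bigl(m_i(T_{\gamma|_{i=0}},T_{\gamma|_{i=1}}),x,y\bigr).
\]
By \eqref{gate}, $q(T_\gamma,x,y)\simeq T_\gamma$. It follows that
\begin{equation}\label{set}
T_\gamma|_{i=b}\simeq T_{\gamma|_{i=b}}
\end{equation}
when $i$ is the first box. For the other boxes \eqref{set} follows by induction.

Let $G=T_\gamma$ and $H=T_{\gamma'}$, where $\gamma$ and $\gamma'$ are the Boolean functions on states given by
\[
\gamma(S)=0\iff|S|=|S_0|,\qquad \gamma'(S)=0\iff|S|=|S_0|-1.
\]
By \eqref{set}, for every box $i$ we have
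\begin{equation}\label{GH}
G|_{i=1}\simeq H|_{i=0}
\end{equation}
as functions of the variables other than $x_i,x'_i$. Also, setting all bits of $G$ according to $S_j$ gives a function homotopic to $u_j(x,y)$.

\emph{The scheme.} The graph $\Gamma$ has vertices $v_G,v_H$, joined by a path of length $3\ell$ for every box $i$. The thirds of this path, counted from $v_G$, are the supports of ports $\sigma_{i,1},\sigma_{i,2},\sigma_{i,3}$. For $j=0,1$ there is also a path of length $\ell+1$ from $v_G$ to a new vertex $o_j$. Its first $\ell$ edges support a port $\tau_j$, and its last edge supports a port $\beta_j$. So every edge has exactly one port. The number $\ell$ may be increased as needed below; nothing defined earlier depends on it.

We define standard columns. Let $t[\beta_j]=u_j$, and let $t$ equal $\nu$ on all other ports. The columns $c_x,c_y$ corresponding to $x,y$ equal $\pi_0,\pi_1$, respectively, on all ports. The pair of columns $(c_i,c'_i)$ corresponding to $(x_i,x'_i)$ equals
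\begin{itemize}
\item $(\pi_1,\pi_0)$ on $\sigma_{i,1}$, and on $\tau_j,\beta_j$ if $i\in S_j$;
\item $(\pi_0,\pi_1)$ on $\sigma_{i,3}$, and on $\tau_j,\beta_j$ if $i\notin S_j$;
\item $(\top,\top)$ on $\sigma_{i,2}$, and $(\nu,\nu)$ on the ports of the other boxes.
\end{itemize}
A function of $C$ applied to maps that are at most $\nu$ gives a map that is at most $\nu$. Using this, we place a fence in $C_D$ on the support of each port other than $\beta_0,\beta_1$, so that its terms give at most $\nu$ on that port.

For $\sigma_{i,1}$ substitute $(f_k(x_i,y),f_k(x'_i,x))$ for $(x_i,x'_i)$ in $G$, where $k=0,1,\dots$. This is a fence from $G$ to $G|_{i=1}$. On this port $c_i$ agrees with $c_y$ and $c'_i$ agrees with $c_x$, with entries in $D$. So all its terms give the same result as $G$, which is at most $\nu$. In the same way we get a fence from $H|_{i=0}$ to $H$ for $\sigma_{i,3}$. For $\sigma_{i,2}$ take a fence in $C$ given by \eqref{GH}. It does not involve $x_i,x'_i$, and all other columns are at most $\nu$ on this port. For $\tau_j$ first set all bits of $G$ according to $S_j$ by the method used for $\sigma_{i,1}$, and then continue by a fence in $C$ to $u_j(x,y)$.

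Make all these fences padded and of the same length $\ell$, and assign $u_j(x,y)$ to $o_j$. Every vertex at distance at most $1$ from one of these supports then carries a term of its fence. Every vertex at distance at most $1$ from $N(\beta_j)$ carries $u_j(x,y)$, which gives exactly $t[\beta_j]$. So the hypotheses of Lemma \ref{glue} hold.

\emph{The formulas.} For every box $i$ take letters $i^-$ and $i^+$. The letter $i^-$ stands for passing the path of $i$ from $v_G$ to $v_H$, and $i^+$ for passing it backwards. A \emph{move} is a word $i^-j^+$. For a product $W$ of moves, let $\Phi_W$ be the chain of the walk that goes from $o_0$ to $v_G$, follows $W$, and then goes to $o_1$.

Letters also act on states. The letter $i^-$ is applicable to $S$ if $i\in S$, and it removes $i$. The letter $i^+$ is applicable if $i\notin S$, and it adds $i$. A word is \emph{legal} if it can be applied to $S_0$ letter by letter and the result is $S_1$.

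For $\omega$-tuples $\mathbf a,\mathbf b$ of boxes put $[\mathbf a\to\mathbf b]=a_1^-b_1^+\cdots a_\omega^-b_\omega^+$. We write $[i\to\mathbf b]$ when all entries of $\mathbf a$ equal $i$. Let $\mathbf e=(e_1,\dots,e_\omega)$. A \emph{loop} is a word
\[
\Lambda(\mathbf a,\mathbf a')=[\mathbf a\to\mathbf e]\,[\mathbf a'\to\mathbf a]\,[\mathbf a\to\mathbf a']\,[\mathbf e\to\mathbf a],
\]
where $\mathbf a,\mathbf a'$ together consist of $2\omega$ distinct elements of $I$. It is applicable to every state $S\subseteq I$ containing these elements, and it returns $S$. Let $Y$ be the product of all loops in a fixed order.

For $i\in I$ let $F(i,h)$ consist of the formulas $\Phi_W$ with
\begin{equation}\label{word}
W=U\,[i\to\mathbf b]\,U'\,V,
\end{equation}
where $U$ is a product of moves, $U'$ is a product of at most $2\omega$ moves, $V$ is a product of loops ending with $Y^h$, and $W$ becomes legal when the $\omega$ letters $i^-$ of the displayed block are deleted. This set is nonempty: take $W=[i\to(1,\dots,\omega)]\,Y^h$. We check the conditions of Lemma \ref{move}.

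\emph{Condition (1).} If $t$ satisfied $\Phi_W$, the class of this chain would be both $u_0$ and $u_1$, because it uses $\beta_0$ and $\beta_1$.

\emph{Condition (2).} The columns $c_x,c_y$ satisfy every $\Phi_W$, with all layers equal to $\pi_0$ or all equal to $\pi_1$. Let $W$ be as in \eqref{word} and let $l\ne i$ be a box. The letters $l^-,l^+$ occur in $W$ as in a legal word. For $c_l$ assign $\pi_1$ to the layers while $l$ is in the current state, and $\pi_0$ while it is not. Each change is made on the middle third of the path of $l$, by Lemma \ref{ch}(a). For $c'_l$ interchange $\pi_0$ and $\pi_1$. So both columns satisfy $\Phi_W$.

\emph{Condition (3).} Let $s$ be any column. Let $R_i\subseteq Q^2$ consist of the pairs of values of the first and last layers that extend to a satisfying assignment, for $s$, of the chain on the path of $i$. A move $i^-j^+$ defines in the same way the composition $R_iR_j^{-1}$. The truth value of $\Phi_W$ on $s$ depends only on the composition of these relations along $W$.

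Split $I$ into \emph{groups} of boxes with equal $R_i$. Call a group \emph{large} if it has more than $6\omega$ elements. At most $K$ elements of $I$ lie outside large groups, so more than $rK$ lie in them. Let $i,j$ lie in large groups $X,X'$, possibly the same, and let $W$ as in \eqref{word} give a formula of $F(i,h+1)$. It suffices to find a word $W'$ with the same composition of relations such that $\Phi_{W'}\in F(j,h)$.

The word $[i\to\mathbf b]\,U'$ mentions at most $5\omega+1$ boxes. Choose a tuple $\mathbf z$ of $\omega$ distinct boxes of $X$ that it does not mention. Choose tuples $\mathbf a$ in $X$ and $\mathbf a'$ in $X'$ so that the $3\omega$ entries of $\mathbf z,\mathbf a,\mathbf a'$ are distinct. Since $V$ ends with $Y^{h+1}$, we can write
\[
V=V_1\,\Lambda(\mathbf a,\mathbf a')\,V_2,
\]
where $V_1,V_2$ are products of loops and $V_2$ ends with $Y^h$. In each loop of $V_1$, replace the boxes of $\mathbf z$ that occur there by distinct boxes of $X$ that occur neither in this loop nor in $\mathbf z$. There are enough of them, since $X$ is large. Call the result $V_1'$, and put
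\[
W'=U\,[\mathbf z\to\mathbf b]\,U'\,V_1'\,[\mathbf a\to\mathbf e]\,[\mathbf a'\to\mathbf a]\ \underline{[j\to\mathbf z]}\ [\mathbf a\to\mathbf a']\,[\mathbf e\to\mathbf a]\,V_2 .
\]
Replacing boxes within a group does not change any relation. Nor does inserting the underlined block, because
\[
[\mathbf a'\to\mathbf a]\,[j\to\mathbf z]\quad\text{defines}\quad(R_jR_i^{-1})^{2\omega}=(R_jR_i^{-1})^{\omega},
\]
which is the relation of $[\mathbf a'\to\mathbf a]$.

It remains to check that $W'$ becomes legal when the letters $j^-$ of the underlined block are deleted. In the legal word obtained from $W$, the state before $V$ is $S_1=I$, since loops do not change the state. So the boxes of $\mathbf z$ belong to the state after $U$. Hence $U[\mathbf z\to\mathbf b]U'$ is applicable to $S_0$ and gives $I\setminus\mathbf z$. The loops of $V_1'$ avoid $\mathbf z$, so they are applicable and return this state. Next comes the loop $\Lambda(\mathbf a,\mathbf a')$, which also avoids $\mathbf z$, with the letters $z_1^+,\dots,z_\omega^+$ inserted. It gives the state $I$, and $V_2$ returns $I$. Exactly $2\omega$ moves stand between the underlined block and $V_2$. Therefore $\Phi_{W'}\in F(j,h)$.
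\end{proof}

\end{document}
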